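\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Sign}{\operatorname{Sign}}

\title[Partial regularity]{Quantitative partial regularity for the fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fractional mean curvature flow of order $2s$ past its singular times, for all $s\in(0,1/2)$ and $n\geq 2$. We prove a theorem of Brakke type: a level set flow which does not fatten and is close in measure to a half-space is a $C^{1,\alpha}$ graph. For smooth initial data we then show that, at almost every level, the singular set has locally finite $n$-dimensional parabolic Hausdorff measure, and that almost all of its time slices have finite $\mathcal H^{n-1-2s}$ measure. For mean convex or star-shaped data no exceptional levels are needed. No monotonicity formula for the flow is used. Its place is taken by an $L^1$ contraction for the thresholding scheme, which makes every level set an almost minimizer of the fractional perimeter.
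\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $n\geq2$, $s\in(0,1/2)$ and $K(z)=|z|^{-n-2s}$. The $2s$-perimeter of a set $E$ in an open set $\Omega$, introduced by Caffarelli-Roquejoffre-Savin \cite{CRS}, is
\[P_{2s}(E,\Omega)=\frac12\iint_{\R^{2n}\setminus(\Omega^c\times\Omega^c)}|\chi_E(x)-\chi_E(y)|K(x-y)\,dxdy.\]
Its first variation is the fractional mean curvature
\[H_E(x)=\text{C.V.}\int_{\R^n}\big(\chi_{E^c}(y)-\chi_E(y)\big)K(x-y)\,dy,\qquad x\in\partial E,\]
where C.V. is the Cauchy principal value. The subject of this paper is the associated gradient flow, in which $\partial E_t$ has outer normal velocity
\begin{equation}\label{flow}
V=-H_{E_t}.
\end{equation}
This is the law of motion attached to the time dependent fractional Allen-Cahn equation, see Imbert-Souganidis \cite{IS}.

The equilibria of \eqref{flow} are by now well studied. Minimizers are regular outside a closed set of dimension at most $n-2$ by \cite{CRS}, and \cite{DFV} treats their generic regularity. Millot-Sire-Wang \cite{MSW} showed that stationary sets arise as limits of solutions of the fractional Allen-Cahn equation and have boundaries of Minkowski codimension one. Wang-Wei-Wu \cite{WWW} used quantitative stratification to bound the volume of the $r$-neighborhood of the transition set by $Cr$, and to show that stationary sets have rectifiable boundaries of finite area. An improvement of flatness theorem for stationary sets appears in \cite{Flat}. The arguments for stationary sets rest on the monotonicity formula, and no counterpart of this formula is known for \eqref{flow}.

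Much less is known about the flow. Smooth solutions exist for a short time \cite{JL}, and they may form singularities even in the plane \cite{CSV}. To continue past singularities, Imbert \cite{Imbert} solved the level set equation
\begin{equation}\label{levelset}
\partial_tu+|\nabla u|\,H_{\{u(\cdot,t)>u(x,t)\}}(x)=0\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
in the viscosity sense, see also Chambolle-Morini-Ponsiglione \cite{CMP}. Each level set of $u$ is a generalized solution of \eqref{flow}. It may fatten \cite{CDNV}, but this happens for at most countably many levels. Regularity of generalized solutions has been studied for entire graphs \cite{CN} and for sets at bounded distance from a graph \cite{Cameron}. To our knowledge, there is no partial regularity theory for a compact set after its first singular time. For the classical mean curvature flow such a theory is due to Brakke \cite{Brakke}. It applies to almost every level set by Evans-Spruck \cite{ES}, and White \cite{White} obtained the optimal bounds for mean convex sets.

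\subsection{Main results}
Throughout the paper we fix
\[\beta=1+2s,\qquad \alpha\in(0,2s).\]
For $X=(x,t)$ let $\|X\|=\max\{|x|,|t|^{1/\beta}\}$ and $Q_r(X)=B_r(x)\times(t-r^\beta,t]$. The Hausdorff measures of this parabolic metric are denoted by $\mathcal P^k$. A moving hypersurface has parabolic dimension $n+2s$. For a solution $u$ of \eqref{levelset} we put
\[E^\lambda=\{u>\lambda\},\qquad Z^\lambda=\{u=\lambda\},\]
and a subscript $t$ indicates a time slice. We say that $Z^\lambda$ does not fatten if $\mathscr L^{n+1}(Z^\lambda)=0$.

\begin{defi}[Regularity scale]
For $X=(x,t)\in Z^\lambda$, let $\rho(X)$ be the supremum of the radii $r\leq t^{1/\beta}$ with the following property. After a rotation of $\R^n$, the sets $\{u>\lambda\}$ and $\{u<\lambda\}$ coincide in $Q_r(X)$ with $\{y_n<f(y',\tau)\}$ and $\{y_n>f(y',\tau)\}$, where $|\nabla f|\leq1$ and, for $\tau\leq\tau'$,
\[|f(y',\tau)-f(z',\tau')-\nabla f(z',\tau')\cdot(y'-z')|\leq r^{-\alpha}\|(y'-z',\tau-\tau')\|^{1+\alpha}.\]
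If there is no such radius we put $\rho(X)=0$. The set of these points with $t>0$ is the \textbf{\textit{singular set}} $\Sing^\lambda$.
\end{defi}

Our main theorem concerns initial functions with the following properties.
\begin{itemize}
\item[(H1)] $u_0:\R^n\to[0,1]$ is Lipschitz and compactly supported.
\item[(H2)] There is $r_*>0$ such that each $x$ with $0<u_0(x)<1$ lies on the boundary of two open balls of radius $r_*$, one contained in $\{u_0>u_0(x)\}$ and the other in $\{u_0<u_0(x)\}$.
\end{itemize}
For instance, the level sets of $u_0$ may be the parallel surfaces close to an arbitrary smooth closed hypersurface.

\begin{thm}\label{main}
Let $u$ solve \eqref{levelset} with $u_0$ satisfying {\rm(H1)} and {\rm(H2)}, and let $S^\lambda_{r,t}=\{x\in Z^\lambda_t:\rho(x,t)<r\}$. Given $t_0>0$, there is $C=C(n,s,\alpha,t_0,u_0)$ such that for all $t\geq t_0$ and $r\in(0,1)$,
\begin{equation}\label{volume}
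\int_0^1\mathscr L^n\big(\mathcal J_r(S^\lambda_{r,t})\big)\,d\lambda\leq Cr^{1+2s}.
\end{equation}
Here $\mathcal J_r$ is the open $r$-neighborhood and the integral is an upper integral. Moreover, for almost every $\lambda\in(0,1)$:
\begin{itemize}
\item[(i)] $Z^\lambda$ does not fatten, and $\Sing^\lambda$ is closed in $\R^n\times(0,\infty)$;
\item[(ii)] $\mathcal P^n(\Sing^\lambda\cap\{t_1\leq t\leq t_2\})<\infty$ whenever $0<t_1<t_2<\infty$;
\item[(iii)] $\mathcal H^{n-1-2s}(\Sing^\lambda_t)<\infty$ for almost every $t>0$.
\end{itemize}
\end{thm}

\begin{rmk}
With the whole of $Z^\lambda_t$ in place of $S^\lambda_{r,t}$, the integral in \eqref{volume} is of order $r$, as in the stationary estimate of \cite{WWW}. Thus the singular set has codimension at least $2s$ inside the moving surface. We do not claim that this exponent is optimal. We also do not treat the exceptional levels, or regularity beyond $C^{1,\alpha}$.
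\end{rmk}

In two classical situations all levels move in the same way, and we obtain a result about one given initial set.

\begin{coro}\label{corollary}
Let $E_0$ be a bounded smooth open set with outer normal $\nu$. Assume that either
\begin{itemize}
\item[(a)] $x\cdot\nu>0$ on $\partial E_0$, or
\item[(b)] $E_0$ is the initial set of a smooth solution $(E_t)_{0\leq t\leq T}$ of \eqref{flow} with $H_{E_t}>0$.
\end{itemize}
Then the level set flow of $E_0$ satisfies {\rm(i)}, {\rm(ii)} and {\rm(iii)} of Theorem \ref{main}.
\end{coro}

Regularity almost everywhere holds for much rougher data, such as the truncated distance from any compact set.

\begin{prop}\label{rough}
Let $u$ solve \eqref{levelset} with $u_0$ bounded and Lipschitz. Then $\mathcal H^{n-1}(\Sing^\lambda_t)=0$ for almost every $(\lambda,t)$.
\end{prop}

These results use the following local regularity theorem. It holds at every level which does not fatten, and it assumes no bound on the energy.

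\begin{thm}\label{epsreg}
There are $\epsilon_0,c>0$, depending only on $n,s,\alpha$, with the following property. Let $u$ solve \eqref{levelset} and suppose that $Z^\lambda$ does not fatten. Let $X=(x,t)$, $r^\beta\leq t$, and let $\Pi$ be a half-space with $x\in\partial\Pi$. If
\[\mathscr L^{n+1}\big((E^\lambda\triangle(\Pi\times\R))\cap Q_r(X)\big)\leq\epsilon_0r^{n+\beta},\]
then $\rho\geq cr$ on $Z^\lambda\cap Q_{r/2}(X)$.
\end{thm}

\begin{rmk}
Fattening has to be excluded. A nonincreasing function of $x_n$ is a stationary solution of \eqref{levelset}, and one of its level sets may be a thin slab.
\end{rmk}

\subsection{Almost minimality of the level sets}
To apply Theorem \ref{epsreg} one has to find many points where the flow is flat. Without a monotonicity formula there are no tangent flows to stratify, and there is not even a bound on the energy density. The next theorem replaces both.

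\begin{thm}\label{almostmin}
Under {\rm(H1)} and {\rm(H2)}, the solution $u$ is Lipschitz in $\R^n\times[0,\infty)$ and vanishes for $x$ outside a fixed ball. There are Borel functions $p_i(x,t)$, $i\in\mathbb N$, with
\begin{equation}\label{L1}
\sup_{i,t}\int_{\R^n}|p_i(x,t)|\,dx<\infty,
\end{equation}
such that the following holds with $m_t(B)=\liminf_{i\to\infty}\int_B|p_i(x,t)|\,dx$. For every $t\geq0$, $\lambda\in(0,1)$, every ball $B$ and every set $F$ with $F\setminus B=E^\lambda_t\setminus B$,
\begin{equation}\label{am}
P_{2s}(E^\lambda_t,B)\leq P_{2s}(F,B)+m_t(B).
\end{equation}
\end{thm}

The error in \eqref{am} does not depend on $\lambda$. It is much smaller than the natural size $r^{n-2s}$ of the perimeter in all but $Cr^{2s-n}$ balls of a grid of size $r$. In the other balls, a slowly moving level set is close to a minimizing nonlocal minimal surface.

Several ideas come from earlier work. Estimate \eqref{L1} is a nonlocal and discrete counterpart of the bound of Evans-Spruck \cite{ES} on the integral of the classical mean curvature over all level sets. We prove it for the thresholding scheme of Caffarelli-Souganidis \cite{CS}, by carrying a calibration from each step to the next. Nonlocal calibrations were introduced by Cabr\'e \cite{Cabre} and Pagliari \cite{Pagliari}. The proof of Theorem \ref{epsreg} follows the compactness scheme of \cite{CRS}, with barriers driven by an ordinary differential equation as in Silvestre \cite{Silvestre}.

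Section 2 collects the facts that we quote. Section 3 proves a clearing-out lemma, Section 4 an improvement of flatness, and Section 5 deduces Theorem \ref{epsreg}. Section 6 is devoted to Theorem \ref{almostmin}. In Section 7 we divide dyadic cubes into good and bad ones. Sections 8 and 9 complete the proofs of the remaining results.

\textbf{Notations.}
\begin{itemize}
\item $|A|$ is the Lebesgue measure of a set in space or in space-time.
\item $x=(x',x_n)$. Primes also mark balls in $\R^{n-1}$ and cylinders in $\R^{n-1}\times\R$. The center is omitted when it is the origin.
\end{itemize}

\section{Preliminaries}

For bounded Lipschitz $u_0$, problem \eqref{levelset} has a unique bounded viscosity solution. It is continuous, and Lipschitz in $x$. The comparison principle holds, the evolution of a level set depends only on the initial sets $\{u_0>\lambda\}$ and $\{u_0<\lambda\}$, and it agrees with a smooth solution of \eqref{flow} as long as one exists. See \cite{Imbert,CMP}.

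By a \textbf{\textit{flow}} we mean a triple
\[E^+=\{u>\lambda\},\qquad E^-=\{u<\lambda\},\qquad Z=\{u=\lambda\},\qquad\text{with }|Z|=0,\]
or its image under a rigid motion, a time translation or a parabolic dilation. The characteristic function of each of the open sets $E=E^\pm$ is a viscosity supersolution of \eqref{levelset}, by the relabeling and stability properties of the equation. We use two consequences.
\begin{itemize}
\item[(F1)] If $B_r(x)\subset E_t$, then $E_{t+\tau}$ contains the ball with center $x$ and radius $(r^\beta-c_{n,s}\tau)^{1/\beta}$, as long as this radius is positive.
\item[(F2)] Let $X=(x,t)\notin E$. Let $G=\{\varphi>0\}$, where $\varphi$ is smooth, $\varphi(X)=0$ and $\nabla\varphi(X)\neq0$. Suppose $G\cap Q_\sigma(X)\subset E$ for some $\sigma>0$. If $F\subset E_t$ coincides with $G_t$ near $x$, then the outer normal velocity of $G$ satisfies $V_G(X)\geq-H_F(x)$.
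\end{itemize}
The first is comparison with shrinking balls. The second is the viscosity inequality, in the form in which the test function is used only in a small ball. By (F1), if a continuously moving open set lies in $E_\tau$ for $\tau<t$, then it also lies in $E_t$ at time $t$. Hence (F2) applies at a first time of contact.

Next we recall the thresholding scheme. Let $K_1$ be the heat kernel of $(-\Delta)^s$ at time one, multiplied by a constant so that $K_1(z)/K(z)\to1$ as $|z|\to\infty$, see \cite{BG}. It is positive, integrable and radially decreasing. The kernels $K_\epsilon(z)=\epsilon^{-n-2s}K_1(z/\epsilon)$ satisfy
\begin{equation}\label{kernel}
K_\epsilon\leq CK,\qquad K_\epsilon\to K\ \text{pointwise as }\epsilon\to0.
\end{equation}
Put $T_\epsilon A=\{K_\epsilon*(\chi_A-\chi_{A^c})>0\}$.

\begin{thm}[Caffarelli-Souganidis \cite{CS}]\label{CSthm}
Let $h=c\epsilon^\beta$ with a suitable $c=c(n,s)$, and suppose that $\{u_0=\lambda\}$ is the common boundary of $\{u_0>\lambda\}$ and $\{u_0<\lambda\}$. As $\epsilon\to0$, the characteristic function of $T_\epsilon^{\lfloor t/h\rfloor}\{u_0>\lambda\}$ converges locally uniformly to $1$ in $\{u>\lambda\}$ and to $0$ in $\{u<\lambda\}$.
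\end{thm}

Finally, we need the regularity of minimizers.

\begin{thm}[Caffarelli-Roquejoffre-Savin \cite{CRS}]\label{CRSthm}
If $F$ minimizes $P_{2s}$ in every ball, then, after a change on a null set, $F$ is a $C^1$ domain away from a closed set $\Sigma\subset\partial F$ with $\mathcal H^d(\Sigma)=0$ for all $d>n-2$.
\end{thm}

\section{A clearing-out lemma}

In this section $E$ is one of the two phases of a flow. We first show that a ball in $E$ grows if the complement of $E$ is sparse around it.

\begin{lem}\label{growth}
There is $\eta_1=\eta_1(n,s)>0$ such that, if $\overline{B_r(x)}\subset E_t$ and
\[\big|(B_{4r}(x)\times(t,t+r^\beta))\setminus E\big|\leq\eta_1r^{n+\beta},\]
then $\overline{B_{2r}(x)}\subset E_{t+r^\beta}$.
\end{lem}

\begin{proof}
We may take $(x,t)=0$ and $r=1$. Let $C_0$ be the curvature of $B_{1/2}$. Choose $\ell\in(0,1)$ with $\int_{B_1\setminus B_\ell}K\geq C_0+2$, and set $C_1=2\ell^{-n-2s}$ and $\eta_1=1/(4C_1)$. The function $f(t)=|\overline{B_4}\setminus E_t|$ is upper semicontinuous. Hence there is a smooth $g\geq f$ on $[0,1]$ with $\int_0^1g\leq2\eta_1$. Put
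\[R(t)=1+\frac32t-C_1\int_0^tg.\]
Then $1/2\leq R\leq5/2$ and $R(1)\geq2$.

Suppose that $\overline{B_{R(t)}}$ contains a point $y\notin E_t$ for a first time $t\in(0,1]$. By (F1), $y\in\partial B_{R(t)}$. Apply (F2) with
\[F=B_{R(t)}\cup\big(E_t\cap B_1(y)\setminus B_\ell(y)\big).\]
The complement of $B_{R(t)}$ contains a half-space with $y$ on its boundary, so
\[R'(t)\geq-C_0+\int_{B_1\setminus B_\ell}K-C_1f(t)\geq2-C_1g(t).\]
This contradicts the definition of $R$.
\end{proof}

\begin{lem}[Clearing out]\label{clear}
There is $\eta_0=\eta_0(n,s)>0$ such that $|Q_r(X)\setminus E|\leq\eta_0r^{n+\beta}$ implies $X\in E$.
\end{lem}

\begin{proof}
Let $X=0$, $r=1$ and $A=Q_1\setminus E$. Fix a small $c=c(n,s)$. If $\eta_0$ is small, the weak type estimate for the parabolic maximal function gives a point $(x,t)\in E$, with $|x|<c$ and $-2c<t<-c$, such that
\[\big|A\cap(B_{4\varrho}(x)\times(t,t+2\varrho^\beta))\big|\leq\eta_1\varrho^{n+\beta}\quad\text{for all }\varrho>0.\]
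Define
\[r_0^\beta=(2^\beta-1)|t|,\qquad r_j=2^{-j}r_0,\qquad t_j=t+\frac{r_j^\beta}{2^\beta-1}.\]
Then $t_0=0$ and $t_{j-1}-t_j=r_j^\beta$. For $j\geq1$ the cylinder $B_{4r_j}(x)\times(t_j,t_{j-1})$ lies in $Q_1$, and $t_{j-1}\leq t+2r_j^\beta$. Since $E$ is open, $\overline{B_{r_j}(x)}\subset E_{t_j}$ for large $j$. By Lemma \ref{growth} this inclusion passes from $j$ to $j-1$. Hence it holds for $j=0$, and $r_0\geq c>|x|$.
\end{proof}

\section{Improvement of flatness}

\begin{defi}
Let $X=(x,t)\in Z$ and $|e|=1$. A flow is $(e,\delta)$-flat in $Q_r(X)$ if in this cylinder $E^+$ contains $\{(y-x)\cdot e<-\delta r\}$ and $E^-$ contains $\{(y-x)\cdot e>\delta r\}$.
\end{defi}

\begin{thm}\label{improve}
There is $k_0=k_0(n,s,\alpha)$ such that the following holds for $k\geq k_0$. Suppose that a flow is defined for $-2^{k\beta}<t\leq0$, that $0\in Z$, and that it is $(e^j,2^{(j-k)\alpha})$-flat in $Q_{2^j}$ for $j=0,\dots,k$. Then it is $(e,2^{-(k+1)\alpha})$-flat in $Q_{1/2}$ for some $e$.
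\end{thm}

We argue by contradiction, and consider a sequence of counterexamples with $k\to\infty$. Put $\delta=2^{-k\alpha}$ and rotate so that $e^0=e_n$. Since $E^+$ and $E^-$ are disjoint, $|e^{j+1}-e^j|\leq C\delta2^{j\alpha}$. Consequently, for $Y=(y,t)$,
\begin{equation}\label{global}
\mp y_n>C\delta(1+\|Y\|)^{1+\alpha}\quad\Longrightarrow\quad Y\in E^\pm.
\end{equation}
There is no restriction on $y$ here, because the condition is void for $|y|\geq2^k$. On any bounded set of points $(x',t)$, and for large $k$, define
\[\begin{aligned}
v_k^-(x',t)&=\delta^{-1}\min\{x_n\in[-1,1]:(x,t)\notin E^+\},\\
v_k^+(x',t)&=\delta^{-1}\max\{x_n\in[-1,1]:(x,t)\notin E^-\},\\
\bar v_k(x',t)&=\delta^{-1}\int_{-1}^1\big(\chi_{E^+}(x,t)-\chi_{\{x_n<0\}}\big)\,dx_n.
\end{aligned}\]
The functions $v_k^-$ and $\bar v_k$ are lower semicontinuous, $v_k^-\leq\bar v_k\leq v_k^+$, and
\begin{equation}\label{growthv}
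|v_k^\pm(x',t)|\leq C(1+\|(x',t)\|)^{1+\alpha}.
\end{equation}
Exchanging $E^+$ with $E^-$ and reflecting $x_n$ turns $v_k^-$ into $-v_k^+$. Since $|Z|=0$, it turns $\bar v_k$ into a function equal to $-\bar v_k$ almost everywhere. So each statement about $v_k^-$ has a symmetric one about $v_k^+$.

The linearized operator is a negative multiple of $(-\Delta)^{\beta/2}$ on $\R^{n-1}$:
\[Lw(x')=2\,\text{C.V.}\int_{\R^{n-1}}\frac{w(x'+z)-w(x')}{|z|^{n+2s}}\,dz.\]

\begin{lem}\label{linear}
Fix $0<\kappa<1$ and $R\geq4$. Let $(x',t)\in Q'_{R/2}$ and let $\varphi$ be smooth, with $\varphi$, $\nabla\varphi$, $D^2\varphi$ and $\partial_t\varphi$ bounded by $\Lambda$. Suppose that $\varphi\leq v_k^-$ in $B'_\kappa(x')\times(t-\sigma,t]$ for some $\sigma>0$, with equality at $(x',t)$. Then
\[\begin{aligned}
\partial_t\varphi(x',t)\geq{}&2\,\mathrm{C.V.}\int_{|z|<\kappa}\frac{\varphi(x'+z,t)-\varphi(x',t)}{|z|^{n+2s}}\,dz\\
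&+2\int_{\kappa<|z|<R}\frac{\bar v_k(x'+z,t)-\varphi(x',t)}{|z|^{n+2s}}\,dz-CR^{\alpha-2s}-o(1),
\end{aligned}\]
where $C=C(n,s,\alpha)$, and $o(1)\to0$ as $k\to\infty$ for fixed $\kappa,R,\Lambda$.
\end{lem}

\begin{proof}
Apply (F2) at $x=(x',\delta\varphi(x',t))$ with $G=\{y_n<\delta\varphi\}$. Let $F$ be equal to $G_t$ in $B'_\kappa(x')\times(-1,1)$ and to $E_t^+$ elsewhere. We have $V_G=\delta\partial_t\varphi+O(\delta^3)$ and
\[-H_F(x)=2\,\text{C.V.}\int\big(\chi_F(y)-\chi_{\{y_n<x_n\}}\big)K(x-y)\,dy.\]
Write $y'=x'+z$ and split the integral into three parts.

The region $|z|<\kappa$, $|y_n|<1$ contributes
\[2\,\text{C.V.}\int_{|z|<\kappa}\Gamma\Big(\delta\,\frac{\varphi(x'+z,t)-\varphi(x',t)}{|z|}\Big)\frac{dz}{|z|^{n+2s-1}},\]
where $\Gamma(q)=\int_0^q(1+\zeta^2)^{-\frac{n+2s}2}d\zeta$. The function $\Gamma(q)-q$ is odd and its derivative is $O(q^2)$. Pairing $z$ with $-z$, we see that $\Gamma(q)$ may be replaced by $q$ with an error $O(\delta^3)$.

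In the region $\kappa<|z|<R$, $|y_n|<1$, the integrand is supported where $|y_n|=O(\delta)$. There $K(x-y)=|z|^{-n-2s}+O(\delta^2)$, and we get $\delta$ times the second integral of the statement, up to $O(\delta^3)$.

By \eqref{global} and \eqref{growthv}, for large $k$ the rest of the integrand is supported where $|y-x|\geq R$ and $|y_n|\leq C\delta|y-x|^{1+\alpha}$. This set contributes at most $C\delta R^{\alpha-2s}$. Dividing by $\delta$ gives the claim.
\end{proof}

\begin{lem}\label{compact}
Along a subsequence, $v_k^+$ and $v_k^-$ converge locally uniformly in $\R^{n-1}\times(-\infty,0]$ to the same continuous function $v$.
\end{lem}

\begin{proof}
Fix $R\geq4$, and let $M\geq1$ be a bound for $|v_k^\pm|$ in $Q'_{2R}$. We shall find $\gamma,r_0\in(0,1)$ with the following property. Let $r_j=4^{-j}r_0$. For each $j$, all large $k$ and all $X'\in Q'_{R/4}$, there are nested intervals
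\[[-M,M]=[a_0,b_0]\supset\dots\supset[a_j,b_j],\qquad b_i-a_i=2M4^{-\gamma i},\]
such that $a_i\leq v_k^-\leq v_k^+\leq b_i$ in $Q'_{r_i}(X')$. The lemma then follows as in the Arzel\`a-Ascoli theorem.

\textbf{Step 1.} Normalization.

Assume the claim for $j$. Rescale $Q'_{r_j}(X')$ to $Q'_1$, and let $w^\pm,\bar w$ be the rescaled versions of $(v_k^\pm-a_j)/(b_j-a_j)$ and $(\bar v_k-a_j)/(b_j-a_j)$. They take values in $[0,1]$ in $Q_1'$. Since the intervals are nested,
\begin{equation}\label{tail}
\bar w(y',t)\geq1-(4|y'|)^\gamma\quad\text{for }1\leq|y'|\leq R/r_j+1,\ -1<t\leq0.
\end{equation}
In the new variables, the error terms of Lemma \ref{linear} are multiplied by $r_j^\beta/(b_j-a_j)\leq r_0^\beta$.

Let $A=B'_1\setminus B'_{3/4}$ and $f(t)=\int_A\bar w(y',t)\,dy'$. By the symmetry noted above, we may assume $\int_{-1}^{-1/2}f\geq|A|/4$. As $f$ is lower semicontinuous, there is $g\in C_c^\infty(-1,-1/2)$ with $0\leq g\leq f$ and $\int g\geq|A|/5$.

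\textbf{Step 2.} A barrier.

Fix a smooth $\psi:\R^{n-1}\to[0,1]$, equal to $1$ on $B'_{1/4}$ and vanishing outside $B'_{1/2}$. Since $L\psi>0$ on $\{\psi=0\}$, there is $C_2$ with $L\psi\geq-C_2\psi$ on $\overline{B'_{1/2}}$. Let $c_1=2^{-n-2s}$, and let $\mu$ solve
\[\mu'=c_1g-C_2\mu,\qquad \mu(-1)=0.\]
Then $\mu\geq c_2(n,s)>0$ on $[-1/2,0]$. Put
\[\varphi=\mu(t)\psi(x')-2\tau(2+t),\qquad \tau=C_3\int_{|y'|\geq1}\frac{(4|y'|)^\gamma-1}{|y'|^{n+2s}}\,dy'+C_3r_0^\beta,\]
with $C_3=C_3(n,s,\alpha)$ large. We claim that $\varphi<w^-$ in $Q_1'$ for large $k$.

Otherwise there is a first contact point $(x',t)$. There $\varphi\geq0$, so $t>-1$ and $x'\in B'_{1/2}$. Apply Lemma \ref{linear} with $\kappa=r_j/4$. At time $t$ we have $\bar w-\varphi\geq0$ in $B_1'$ and $\bar w-\varphi\geq\bar w$ outside $B'_{1/2}$. Also $\varphi(\cdot,t)\leq\varphi(x',t)$ outside $B_1'$. Together with \eqref{tail}, this gives
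\[\partial_t\varphi(x',t)\geq\mu(t)L\psi(x')+c_1f(t)-\tau\geq-C_2\mu(t)\psi(x')+c_1g(t)-\tau.\]
But $\partial_t\varphi=\mu'\psi-2\tau\leq c_1g-C_2\mu\psi-2\tau$, a contradiction.

\textbf{Step 3.} The choice of $\gamma$ and $r_0$.

By Step 2, $w^-\geq c_2-4\tau$ in $Q'_{1/4}$. Choose $\gamma$ and $r_0$ so small that $\tau\leq c_2/8$ and $1-4^{-\gamma}\leq c_2/2$. Then the claim holds for $j+1$ with $b_{j+1}=b_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{improve}]
Let $v$ be given by Lemma \ref{compact}. It satisfies \eqref{growthv}, and $v(0)=0$ because $0\in Z$. Letting $k\to\infty$ and then $R\to\infty$ in Lemma \ref{linear} and in its symmetric version, we find that $v$ is a viscosity solution of $\partial_tv=Lv$ for $t<0$.

For $T>0$, let $w$ be the convolution of $v(\cdot,-T)$ with the heat kernel of $L$ at time $t+T$. It is well defined, and smooth for $t>-T$, since $1+\alpha<\beta$. Take $\alpha'\in(\alpha,2s)$ and
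\[\Psi=e^{Ct}(1+|x'|^2)^{\frac{1+\alpha'}2}+|t|^{-1}.\]
For large $C$ this is a strict supersolution, and it dominates $|v-w|$ as $|x'|\to\infty$ or $t\to0$. Hence, for any $\sigma>0$, neither of the functions $\pm(v-w)-\sigma\Psi$ has a positive maximum in $\R^{n-1}\times[-T,0)$. Thus $v=w$ there.

Differentiating the heat kernel and using \eqref{growthv}, at any fixed point we obtain
\[|D^2v|\leq CT^{(\alpha-1)/\beta}\to0\quad\text{as }T\to\infty.\]
So $v$ is affine in $x'$, and therefore independent of $t$. Hence $v=q\cdot x'$ for some $q\in\R^{n-1}$. The $k$-th flow is then $(e,o(\delta))$-flat in $Q_{1/2}$, with $e$ parallel to $(-\delta q,1)$. This contradicts the choice of the sequence.
\end{proof}

\section{The proof of Theorem \ref{epsreg}}

\begin{proof}[Proof of Theorem \ref{epsreg}]
We may assume $X=0$, $r=1$ and $\Pi=\{x_n<0\}$. Since $|Z|=0$, the hypothesis also says that $E^-$ is close in measure to $\{x_n>0\}$. By Lemma \ref{clear}, in $Q_{7/8}$ we have
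\begin{equation}\label{slab}
\{x_n<-\omega\}\subset E^+,\qquad\{x_n>\omega\}\subset E^-,\qquad\omega=C\epsilon_0^{1/(n+\beta)}.
\end{equation}
Take $k_0$ large, and then $\epsilon_0$ so small that $16\omega\leq2^{-k_0(1+\alpha)}$. Let $Y=(y,t)\in Z\cap Q_{3/4}$. By \eqref{slab}, the flow is $(e_n,2^{-k\alpha})$-flat in $Q_{2^{-k-3}}(Y)$ for $0\leq k\leq k_0$. By Theorem \ref{improve} and induction, it is $(e^k,2^{-k\alpha})$-flat in $Q_{2^{-k-3}}(Y)$ for every $k$.

As before, $|e^{k+1}-e^k|\leq C2^{-k\alpha}$. Hence $e^k\to e(Y)$, with $|e(Y)-e_n|\leq C2^{-k_0\alpha}\leq1/10$, and
\begin{equation}\label{taylor}
|(\tilde y-y)\cdot e(Y)|\leq C\|\tilde Y-Y\|^{1+\alpha}\quad\text{for }\tilde Y=(\tilde y,\tilde t)\in Z\cap Q_{1/8}(Y).
\end{equation}
Since $|\tilde y_n-y_n|\leq2\omega$ is small, \eqref{taylor} gives $|\tilde y_n-y_n|\leq C\|(\tilde y'-y',\tilde t-t)\|$. In particular, a vertical segment in $Q_{3/4}$ meets $Z$ at most once. If it joins the two regions in \eqref{slab}, then it meets $Z$ exactly once, with $E^+$ below and $E^-$ above. So $Z$ is the graph of a function $f$ near $Q_{1/2}$. By \eqref{taylor}, $\nabla f=-e'(Y)/e_n(Y)$, and the estimate in the definition of $\rho$ holds on cylinders of a fixed small radius.
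\end{proof}

Regularity also propagates a little forward in time.

\begin{coro}\label{open}
There is $c>0$ such that, if $Z^\lambda$ does not fatten, $X,Y\in Z^\lambda$ and $\|X-Y\|<c\rho(Y)$, then $X\notin\Sing^\lambda$. In particular $\Sing^\lambda$ is closed in $\R^n\times(0,\infty)$.
\end{coro}

\begin{proof}
Let $r=c'\rho(Y)$ with $c'$ small. The hypothesis of Theorem \ref{epsreg} holds in $Q_r(Y)$ with $\epsilon_0/2$, for the tangent half-space at $Y$. Moving the center and the half-space by a small multiple of $r$, in any direction of space-time, changes the measure in question by at most $\epsilon_0r^{n+\beta}/2$.
\end{proof}

\section{An \texorpdfstring{$L^1$}{L1} contraction for the thresholding scheme}

In this section we assume (H1) and (H2), and prove Theorem \ref{almostmin}. For small $\epsilon$ define
\[u_{j+1}(x)=\sup\{\lambda:x\in T_\epsilon\{u_j>\lambda\}\},\qquad j\geq0.\]
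Then $\{u_{j+1}>\lambda\}=T_\epsilon\{u_j>\lambda\}$. Moreover, $u_{j+1}(x)$ is a median of $u_j$ for the measure $K_\epsilon(x-y)dy$: each of the sets $\{u_j>u_{j+1}(x)\}$ and $\{u_j<u_{j+1}(x)\}$ carries at most half of its mass.

\begin{lem}\label{scheme}
The functions $u_j$ take values in $[0,1]$, are uniformly Lipschitz, and are supported in a fixed ball. They satisfy $\|u_{j+1}-u_j\|_\infty\leq Ch$, and $u_{\lfloor t/h\rfloor}(x)\to u(x,t)$ as $\epsilon\to0$.
\end{lem}

\begin{proof}
The map $u_j\mapsto u_{j+1}$ preserves order and commutes with translations and with the addition of constants. Hence it contracts the sup norm and does not increase Lipschitz constants. Also $T_\epsilon B\subset B$ for every open ball $B$, because a point outside $B$ is on the boundary of a half-space containing $B$. This bounds the supports.

It is enough to prove the third assertion for $j=0$. Let $B$ have radius $r_*$ and let $x\in B$ be at distance $d\leq\epsilon$ from $\partial B$. Let $\Pi\supset B$ be the half-space tangent at the nearest boundary point. Then
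\[K_\epsilon*(\chi_\Pi-\chi_{\Pi^c})(x)\geq cd\epsilon^{-\beta},\qquad K_\epsilon*\chi_{\Pi\setminus B}(x)\leq C.\]
The second bound follows from \eqref{kernel}, since near the point of tangency $\Pi\setminus B$ has thickness $O(|y'|^2)$. Thus $x\in T_\epsilon B$ if $d=C'h$ with $C'$ large. As $K_\epsilon*\chi_B$ is radially nonincreasing about the center of $B$, the set $T_\epsilon B$ contains every point of $B$ at distance at least $C'h$ from $\partial B$.

By (H2), a point at distance at least $C'h$ from $\{u_0=\lambda\}$ lies that deep inside a ball of radius $r_*$ on which $u_0-\lambda$ has one sign. Since $u_0$ is Lipschitz, $|u_1-u_0|\leq Ch$.

Finally, every sequence $\epsilon\to0$ has a subsequence along which $u_{\lfloor t/h\rfloor}(x)$ converges to a Lipschitz function $\bar u$. By Theorem \ref{CSthm}, $\bar u\geq\lambda$ where $u>\lambda$ and $\bar u\leq\lambda$ where $u<\lambda$, for all $\lambda\in(0,1)$. Hence $\bar u=u$.
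\end{proof}

Let $\Sign(q)$ be $\{1\}$, $[-1,1]$ or $\{-1\}$ according as $q>0$, $q=0$ or $q<0$. The next lemma is the key estimate.

\begin{lem}\label{calibration}
For $j\geq0$ there are Borel functions
\[\xi_j(x,y)\in\Sign(u_{j+1}(x)-u_j(y))\]
such that
\begin{equation}\label{meanzero}
\int\xi_j(x,y)K_\epsilon(x-y)\,dy=0\quad\text{for all }x,
\end{equation}
and such that $q_j(y)=\int\xi_j(x,y)K_\epsilon(x-y)\,dx$ satisfies
\[\|q_{j+1}\|_{L^1}\leq\|q_j\|_{L^1}\leq C,\]
with $C$ independent of $j$ and $\epsilon$.
\end{lem}

\begin{proof}
Put $u_{-1}=u_0$ and $\xi_{-1}(x,y)=\operatorname{sign}(u_0(x)-u_0(y))$, and define $q_{-1}$ by the same formula as $q_j$.

\textbf{Step 1.} The bound for $q_{-1}$.

If $0<u_0(y)<1$, the contributions to $q_{-1}(y)$ of the two balls in (H2) cancel. The integral of $K(\cdot-y)$ outside both balls is finite because $2s<1$. So $|q_{-1}|\leq C$ on the bounded set $\{0<u_0<1\}$.

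By \eqref{kernel}, the integral of $|q_{-1}|$ over the rest of $\R^n$ is at most
\[CP_{2s}(\{u_0=1\},\R^n)+CP_{2s}(\{u_0>0\},\R^n).\]
By (H2), the sets $\{u_0>\lambda\}$ have uniformly bounded classical perimeter, hence uniformly bounded $2s$-perimeter. Letting $\lambda\to1$ and $\lambda\to0$, we see that both terms are finite. Thus $\|q_{-1}\|_{L^1}\leq C$.

\textbf{Step 2.} The construction of $\xi_j$ from $\xi_{j-1}$.

Fix $x$ and put
\[\zeta(y)=-\xi_{j-1}(y,x)\in\Sign(u_{j-1}(x)-u_j(y)).\]
The value of $\xi_j(x,y)$ is prescribed except where $u_j(y)=u_{j+1}(x)$. On this set let
\[\xi_j(x,y)=\max\{-1,\min\{1,\zeta(y)+\vartheta\}\}.\]
The integral in \eqref{meanzero} is continuous and nondecreasing in $\vartheta$. By the median property it is nonpositive for $\vartheta=-2$ and nonnegative for $\vartheta=2$. We take the smallest $\vartheta\in[-2,2]$ for which it vanishes; this is a Borel function of $x$.

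The function
\[D_j(x,y)=\xi_j(x,y)+\xi_{j-1}(y,x)=\xi_j(x,y)-\zeta(y)\]
does not change sign in $y$. Indeed, if $u_{j+1}(x)\neq u_{j-1}(x)$, this follows from the monotonicity of $\Sign$. If $u_{j+1}(x)=u_{j-1}(x)$, then $D_j(x,y)$ is zero or has the sign of $\vartheta$.

\textbf{Step 3.} The contraction.

By Step 2 and \eqref{meanzero}, for every $x$,
\[\int|D_j(x,y)|K_\epsilon(x-y)\,dy=\Big|\int D_j(x,y)K_\epsilon(x-y)\,dy\Big|=|q_{j-1}(x)|.\]
If $j\geq1$, then \eqref{meanzero} for $j-1$ gives
\[q_j(y)=\int D_j(x,y)K_\epsilon(x-y)\,dx.\]
Integrating in $y$, we obtain $\|q_j\|_{L^1}\leq\|q_{j-1}\|_{L^1}$. If $j=0$, the antisymmetry of $\xi_{-1}$ gives the same formula with the extra term $q_{-1}(y)$. Hence $\|q_0\|_{L^1}\leq2\|q_{-1}\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almostmin}]
The first assertion follows from Lemma \ref{scheme}. Take $\epsilon_i\to0$, with time steps $h_i$, and let $p_i(\cdot,t)$ be the function $q_j$ for $\epsilon=\epsilon_i$ and $j=\lfloor t/h_i\rfloor$. Lemma \ref{calibration} gives \eqref{L1}.

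Fix $t$, and write $\xi^i$ for the corresponding $\xi_j$. By \eqref{meanzero}, for bounded and compactly supported $w$,
\begin{equation}\label{weak}
\iint\xi^i(x,y)\big(w(x)-w(y)\big)K_{\epsilon_i}(x-y)\,dxdy=-\int p_i(y,t)w(y)\,dy.
\end{equation}
By Lemma \ref{scheme}, if $u(x,t)\neq u(y,t)$ then
\begin{equation}\label{sign}
\xi^i(x,y)=\operatorname{sign}(u(x,t)-u(y,t))\quad\text{for large }i.
\end{equation}

First take $w=g(u(\cdot,t))$, where $g:[0,1]\to[0,1]$ is Lipschitz and nondecreasing, with $g(0)=0$. By \eqref{kernel}, \eqref{sign} and dominated convergence,
\[\iint|w(x)-w(y)|K(x-y)\,dxdy\leq C.\]
Letting $g$ increase to $\chi_{(\lambda,1]}$, we find that $E=E^\lambda_t$ has finite $2s$-perimeter.

Now let $F\setminus B=E\setminus B$, with $P_{2s}(F,B)<\infty$, and take $w=\chi_E-\chi_F$. The integral in \eqref{weak} may be restricted to $\R^{2n}\setminus(B^c\times B^c)$. By \eqref{sign} and dominated convergence, the part containing $\chi_E$ tends to $2P_{2s}(E,B)$. Since $|\xi^i|\leq1$, the part containing $\chi_F$ is at most $2P_{2s}(F,B)+o(1)$ in absolute value. The right hand side of \eqref{weak} is at most $\int_B|p_i(y,t)|\,dy$. This proves \eqref{am}.
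\end{proof}

\section{Good cubes and bad cubes}

We keep the assumptions (H1) and (H2), and fix an exponent
\[d\in(n-2,\,n-\beta).\]
For a half-open dyadic cube $q\subset\R^n$ of side $\ell=\ell(q)$ and a parameter $\theta\in(0,1/2)$, let $B(q)$ be the concentric ball of radius $\ell/\theta$. We only consider times with $t\geq(\ell/\theta)^\beta$, and we put $I(q)=(t-(\ell/\theta)^\beta,t)$.

\begin{defi}[Good/bad cube]
Suppose that $q$ meets $Z^\lambda_t$. We call $q$ good for $(\lambda,t)$ if
\begin{align}
\int_{I(q)}m_\tau(B(q))\,d\tau&\leq\theta\ell^{n+1},\label{good1}\\
\int_{I(q)}\big|(E^\lambda_\tau\triangle E^\lambda_t)\cap B(q)\big|\,d\tau&\leq\theta\ell^{n+\beta}.\label{good2}
\end{align}
Otherwise we call it bad.
\end{defi}

Both conditions are invariant under parabolic dilations, since $m_\tau$ scales like the $2s$-perimeter. In a good cube, the points of small regularity scale are confined to a set of small $d$-dimensional content.

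\begin{lem}\label{goodcube}
There is $\theta=\theta(n,s,\alpha,d)$ such that the following holds. If $Z^\lambda$ does not fatten and $q$ is good for $(\lambda,t)$, then $q\cap S^\lambda_{\theta\ell(q),t}$ is covered by disjoint dyadic cubes $q_a\subset q$ with
\[\ell(q_a)\geq\theta\ell(q),\qquad\sum_a\ell(q_a)^d\leq\frac12\ell(q)^d.\]
\end{lem}

\begin{proof}
Suppose that the lemma fails along a sequence $\theta_i\to0$. After rescaling, we have flows $(E^{i,+},E^{i,-},Z^i)$ for which $q=[0,1)^n$ is good at time $0$. The balls $B^i=B(q)$ exhaust $\R^n$.

\textbf{Step 1.} The limit is a static minimizer.

By \eqref{good1} and \eqref{good2}, there is $\tau_i\in(-1,0)$ such that $F_i=E^{i,+}_{\tau_i}$ satisfies
\[|(F_i\triangle E^{i,+}_0)\cap B^i|\leq3\theta_i,\]
and satisfies \eqref{am} in every ball $B\subset B^i$ with error at most $3\theta_i$. Comparing with $F_i\setminus B$, we get $P_{2s}(F_i,B)\leq P_{2s}(B,\R^n)+3\theta_i$. By the compact embedding of $W^{2s,1}$ in $L^1$, a subsequence of $F_i$ converges in $L^1_{\rm loc}(\R^n)$ to a set $F$.

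Let $F'\setminus B=F\setminus B$, with $P_{2s}(F',B)<\infty$, and put $F_i'=(F'\cap B)\cup(F_i\setminus B)$. Then
\[|P_{2s}(F'_i,B)-P_{2s}(F',B)|\leq\int_B\int_{(F_i\triangle F)\setminus B}K(x-y)\,dydx\to0,\]
because $K(x-y)$ is integrable on $B\times B^c$. By Fatou's lemma, $P_{2s}(F,B)\leq P_{2s}(F',B)$. Thus $F$ is a minimizer in every ball. By \eqref{good2},
\begin{equation}\label{static}
E^{i,+}\to F\times(-\infty,0]\quad\text{in }L^1_{\rm loc}(\R^n\times(-\infty,0]).
\end{equation}

\textbf{Step 2.} The covering.

Let $\Sigma$ be as in Theorem \ref{CRSthm}. The compact set $\Sigma\cap\bar q$ is $\mathcal H^d$-null. So it has an open neighborhood $U$ such that $U\cap q$ is covered by finitely many disjoint dyadic cubes $q_a\subset q$ with $\sum\ell(q_a)^d\leq1/2$.

Let $y\in\bar q\setminus U$. If $y\notin\partial F$, then \eqref{static} and Lemma \ref{clear} show that $Z^i_0$ avoids a fixed neighborhood of $y$ for large $i$. If $y\in\partial F$, then $F$ is a $C^1$ domain near $y$. By \eqref{static}, for some $r_y>0$ and all large $i$, Theorem \ref{epsreg} applies in $Q_{r_y}(y,0)$. Hence $\rho\geq cr_y$ on $Z^i_0\cap B_{r_y/2}(y)$.

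Since $\bar q\setminus U$ is compact, there is $c'>0$ such that $\rho\geq c'$ on $Z^i_0\cap q\setminus U$ for all large $i$. Once $\theta_i<c'$ and $\theta_i<\min_a\ell(q_a)$, the cubes $q_a$ satisfy the conclusion. This is a contradiction.
\end{proof}

From now on $\theta$ is fixed. Let $N_\ell(\lambda,t)$ be the number of bad cubes of side $\ell$. It is a measurable function of $(\lambda,t)$.

\begin{lem}\label{badcube}
If $\ell\leq1$ and $t\geq(\ell/\theta)^\beta$, then $\int_0^1N_\ell(\lambda,t)\,d\lambda\leq C\ell^{\beta-n}$.
\end{lem}

\begin{proof}
We count separately the cubes which violate each condition.

\textbf{Case 1.} Condition \eqref{good1} fails.

The balls $B(q)$ with $\ell(q)=\ell$ have bounded overlap. By \eqref{L1}, $\sum_qm_\tau(B(q))\leq C$ for every $\tau$. Hence at most $C\ell^{\beta-n-1}$ cubes violate \eqref{good1}, and they do not depend on $\lambda$. Since $u$ is Lipschitz, the levels $\lambda$ for which $Z^\lambda_t$ meets a given cube lie in an interval of length $C\ell$. The total contribution is at most $C\ell^{\beta-n}$.

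\textbf{Case 2.} Condition \eqref{good2} fails.

The integral in $\lambda$ of the left hand side of \eqref{good2} equals
\[\int_{I(q)}\int_{B(q)}|u(x,\tau)-u(x,t)|\,dxd\tau\leq C\ell^{n+2\beta},\]
because $u$ is Lipschitz in time. So a given cube violates \eqref{good2} for a set of levels of measure at most $C\ell^\beta$. Only $C\ell^{-n}$ cubes meet the support of $u(\cdot,t)$, and the total contribution is again at most $C\ell^{\beta-n}$.
\end{proof}

\section{The proof of Theorem \ref{main} and Corollary \ref{corollary}}

\begin{proof}[Proof of Theorem \ref{main}]
The sets $Z^\lambda$ are disjoint, so all but countably many are null. We consider only those levels. For them, (i) follows from Corollary \ref{open}.

\textbf{Step 1.} The proof of \eqref{volume}.

Fix a dyadic $\ell_0\leq1$ with $(\ell_0/\theta)^\beta\leq t_0$. We may assume $r<\theta\ell_0$, since otherwise the estimate is trivial. Start with the dyadic cubes of side $\ell_0$ which meet $S=S^\lambda_{r,t}$. As long as the family contains a cube $q$ with $\theta\ell(q)\geq r$, replace it as follows.
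\begin{itemize}
\item If $q$ is good, replace it by the cubes of Lemma \ref{goodcube}. They cover $S\cap q$, because $S\subset S^\lambda_{\theta\ell(q),t}$.
\item If $q$ is bad, replace it by its $2^n$ dyadic children.
\end{itemize}
After each replacement we discard the cubes which do not meet $S$. No cube is replaced twice, and the process ends with a cover of $S$ by cubes with $r\leq\ell(q)<r/\theta$.

The sum of $\ell(q)^d$ over the family decreases when a good cube is replaced. It increases by at most $2^n\ell(q)^d$ when a bad cube is replaced. Therefore
\begin{equation}\label{majorant}
\mathscr L^n(\mathcal J_r(S^\lambda_{r,t}))\leq M_r(\lambda,t):=Cr^{n-d}\Big(1+\sum_{r\leq\ell\leq\ell_0}\ell^dN_\ell(\lambda,t)\Big),
\end{equation}
where $\ell$ runs over dyadic numbers. Since $d+\beta-n<0$, Lemma \ref{badcube} gives
\begin{equation}\label{integral}
\int_0^1M_r(\lambda,t)\,d\lambda\leq Cr^{n-d}\,r^{d+\beta-n}=Cr^\beta.
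\end{equation}
This is \eqref{volume}.

\textbf{Step 2.} The proof of (iii).

We have $\Sing^\lambda_t\subset S^\lambda_{r,t}$ for every $r$. Taking maximal $r$-separated subsets, we obtain from \eqref{majorant}
\[\mathcal H^{n-\beta}(\Sing^\lambda_t)\leq C\liminf_{k\to\infty}2^{k\beta}M_{2^{-k}}(\lambda,t).\]
By \eqref{integral} and Fatou's lemma, for each $t\geq t_0$ the right hand side is finite for almost every $\lambda$. Since $t_0$ is arbitrary, Fubini's theorem gives (iii).

\textbf{Step 3.} The proof of (ii).

Let $t_0=t_1/2$, let $r$ be small, and let $X=(x,t)\in\Sing^\lambda$ with $t_1\leq t\leq t_2$. For each $\tau\in(t-r^\beta,t)$, the ball $B_{Cr}(x)$ contains a point $y\in Z^\lambda_\tau$. Otherwise it would lie in one phase at time $\tau$, and (F1) would give $X\notin Z^\lambda$. By Corollary \ref{open}, $\rho(y,\tau)<Cr$. Hence, for a larger constant $C'$,
\[B_r(x)\subset\mathcal J_{C'r}(S^\lambda_{C'r,\tau})\quad\text{for all }\tau\in(t-r^\beta,t).\]
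Take a maximal $2r$-separated family of such points $X$ in the parabolic metric, and let $N$ be its cardinality. The cylinders $Q_r(X)$ are disjoint, so
\[Nr^{n}\leq Cr^{-\beta}\int_{t_0}^{t_2}M_{C'r}(\lambda,\tau)\,d\tau.\]
By \eqref{integral} and Fatou's lemma, for almost every $\lambda$ the right hand side stays bounded along a sequence $r\to0$. Letting $t_1,t_2$ run over the rationals, we obtain (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
In case (a), let $g$ be the positively $1$-homogeneous function equal to $1$ on $\partial E_0$, and put $u_0=\min\{1,(2-g)_+\}$. This function satisfies (H1) and (H2), and $\{u_0>\lambda\}=(2-\lambda)E_0$. So every level is a parabolic dilation of the flow of $E_0$. Properties (i)--(iii) hold for some level, and they are invariant under such dilations.

In case (b), the surfaces $\partial E_t$, $0\leq t\leq T$, form a smooth foliation. Let $u_0=t/T$ on $\partial E_t$, $u_0=1$ in $E_T$ and $u_0=0$ outside $E_0$. Again (H1) and (H2) hold. By uniqueness, the level $\lambda$ is the flow of $E_0$ translated in time by $\lambda T$. Choose one $\lambda\in(0,1)$ for which (i)--(iii) hold. Since the flow of $E_0$ is smooth up to time $T$, the conclusion follows.
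\end{proof}

\section{Proof of Proposition \ref{rough}}

\begin{proof}[Proof of Proposition \ref{rough}]
By the coarea formula, it suffices to show that almost every $X$ with $\nabla u(X)\neq0$ is a regular point of its own level set. We may discard the countably many levels which fatten, since $\nabla u=0$ almost everywhere on them. By Egorov's theorem, we may work on a measurable set $G$ on which $|\nabla u|\geq c_0>0$ and on which $u$ is differentiable in $x$ uniformly.

Let $X=(x,t)$ be a point of parabolic density one of $G$, and let $\lambda=u(X)$. For small $r$ there is $(y,\tau)\in G\cap Q_{2r}(X)$ with $\tau<t-r^\beta$. Let $l$ be the first order Taylor polynomial of $u(\cdot,\tau)$ at $y$, and fix a large $N$. Then $|u(\cdot,\tau)-l|=o(r)$ in $B_{3Nr}(y)$ as $r\to0$.

Consider a point of $B_r(x)$ at distance at least $\sigma r$ from the hyperplane $\{l=\lambda\}$, where $\sigma\in(0,1)$. For small $r$, it lies at depth at least $\sigma r/2$ in a ball of radius $Nr$ on which $u(\cdot,\tau)-\lambda$ has the sign of $l-\lambda$. By (F1), the radius of this ball decreases by at most $CN^{-2s}r$ up to time $t$. If $N$ is large in terms of $\sigma$, the point therefore stays in the same phase.

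Thus, in $Q_r(X)$, the functions $u-\lambda$ and $l-\lambda$ have the same sign outside the $\sigma r$-neighborhood of $\{l=\lambda\}$. In particular $x$ lies in this neighborhood. For $\sigma$ small, Theorem \ref{epsreg} applies and gives $\rho(X)>0$.
\end{proof}

\end{document}
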